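\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\tO}{\widetilde O}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\numberwithin{equation}{section}

\begin{document}

\title[Instability of large solitary waves]{On the instability of large solitary waves\\ of the Serre--Green--Naghdi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

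\begin{abstract}
The Serre--Green--Naghdi equations have an explicit solitary wave for every speed $c>1$. The associated spectral problem has infinite Morse index, so the Hamiltonian--Krein index formula does not apply. The momentum increases with $c$, small waves are known to be linearly stable, and simulations have suggested that all of the waves are stable. We prove that all sufficiently fast waves are unstable. They have at least $(\frac{8}{3\pi^2}+o(1))\log c$ nonreal unstable eigenvalues, whose asymptotics we compute, and they are orbitally unstable for the nonlinear equations.
\end{abstract}

\maketitle

\section{Introduction}

Linearizing a Hamiltonian equation at a solitary wave produces a spectral problem governed by a self-adjoint operator $L$, the Hessian of the energy in the moving frame. If the number $\kappa_-(L)$ of its negative directions is finite, then under suitable hypotheses the number of unstable eigenvalues is bounded by the Hamiltonian--Krein index
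\begin{equation}\label{eq:index}
\kappa_{\rm Ham}=\kappa_-(L)-\kappa_-(\mathbf D),
\end{equation}
where $\mathbf D$ is a finite matrix built from the kernel of $L$ (see \cite{kp}). In the basic case $\kappa_-(L)=1$, stability is decided by the sign of the derivative of the momentum with respect to the speed. Much work has gone into extending \eqref{eq:index} to unbounded symplectic structures. The problem $Lu=\lambda u'$ was treated by M.~Stanislavova and A.~Stefanov \cite{ss}, and by A.~Kostenko and N.~Nicolussi \cite{kn} in a Krein space setting. KdV-type problems are covered by \cite{ks}, and a very general theory is due to Z.~Lin and C.~Zeng \cite{lz}.

These index formulas require $\kappa_-(L)<\infty$. That condition fails for solitary waves in two-way models of gravity water waves, and one would like to know whether the momentum criterion survives there. We answer this question for the standard fully nonlinear shallow water model, the Serre--Green--Naghdi equations \cite{serre,gn}
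\begin{equation}\label{eq:sgn}
\begin{gathered}
h_t+(hu)_x=0,\qquad (hu)_t+(hu^2+p)_x=0,\\
p=\tfrac12h^2+\tfrac13h^2(\partial_t+u\partial_x)^2h,\qquad x\in\R.
\end{gathered}
\end{equation}
Here $h>0$ is the depth and $u$ is the velocity. For every $c>1$ there is a solitary wave $(h_c,u_c)(x-ct)$, where
\begin{equation}\label{eq:wave}
h_c(x)=1+(c^2-1)\sech^2\Big(\frac{\sqrt{3(c^2-1)}}{2c}\,x\Big),\qquad u_c=c\Big(1-\frac1{h_c}\Big).
\end{equation}
In the variables $h-1$ and $K=u-\frac1{3h}(h^3u_x)_x$, the system is Hamiltonian with momentum $\cP=\int(h-1)K\,dx$ (cf.\ \cite{li2}). For the primitive $w$ of a perturbation, the spectral problem is a matrix analogue of the one in \cite{kn,ss}:
\[
-(Lw')'=\Lambda\begin{pmatrix}0&1\\1&0\end{pmatrix}w',\qquad
L\sim\begin{pmatrix}1&-c\\-c&(1-\frac13\partial_x^2)^{-1}\end{pmatrix}\quad\text{as }|x|\to\infty.
\]
The symbol of the limit operator has negative determinant, so $\kappa_-(L)=\infty$.

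\begin{definition}
A number $\Lambda$ with $\re\Lambda>0$ is an \emph{unstable eigenvalue} of the wave \eqref{eq:wave} if the linearization of \eqref{eq:sgn} at this wave has a solution $\E^{\Lambda t}W(x-ct)$, where $W\ne0$ is smooth and decays exponentially with all its derivatives.
\end{definition}

Y.~A.~Li \cite{li1} proved that waves with $c$ close to $1$ are linearly stable. To our knowledge, the question for the remaining speeds has been open since then. The evidence has pointed to stability: $d\cP/dc>0$ for all $c>1$ (see Remark \ref{rem:mom}), and the solitary waves were found to be stable in the simulations of \cite{dk,mid}. Numerical instabilities were reported for large periodic waves in \cite{cc}. In a different model with infinite Morse index, R.~Pego, P.~Smereka and M.~Weinstein \cite{psw} discovered oscillatory instabilities of solitary waves by computing the Evans function numerically.

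To state our results, define $\theta_k>0$, $k\in\N$, by
\begin{equation}\label{eq:theta}
\theta_k+2\arctan(\theta_k/2)=2\pi k,
\end{equation}
and put
\begin{equation}\label{eq:ck}
J(\theta):=\int_0^{1/2}\frac{\theta\sin\theta r+2(1-\cos\theta r)}{r(1-r)}\,dr,\qquad
c_k:=\tfrac12\exp\big(\tfrac34J(\theta_k)-1\big).
\end{equation}

\begin{theorem}\label{th:main}
There is $c_0>1$ such that for every $c\ge c_0$ the wave \eqref{eq:wave} is spectrally unstable. More precisely:
\begin{itemize}
\item[{\rm(i)}] For each $k$ with $2c_k\le c$ there is an unstable eigenvalue $\Lambda_k$ with
\[
\re\Lambda_k=\frac{\sqrt3\,\theta_k^2}{2(\theta_k^2+8)}\,\frac{\log(c/c_k)}{c^3}+O(c^{-4}),\qquad
\im\Lambda_k=\frac{\sqrt3\,\theta_k}{4c}+O(c^{-2}),
\]
uniformly in $k$.
\item[{\rm(ii)}] The number of nonreal unstable eigenvalues is at least
\[
\frac8{3\pi^2}\log c-O(\log\log c).
\]
\end{itemize}
\end{theorem}

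\begin{theorem}\label{th:nonlin}
Let $c\ge c_0$ and $N\ge2$. There are a classical solution $(h,u)$ of \eqref{eq:sgn} on $(-\infty,0]\times\R$ with $\inf h>0$, a function $x_0(t)$, and constants $C,\alpha>0$ such that
\[
\|h(t)-h_c(\cdot-x_0(t))\|_{H^N}+\|u(t)-u_c(\cdot-x_0(t))\|_{H^{N+1}}\le C\E^{\alpha t},\qquad t\le0,
\]
while
\[
\inf_{x_1\in\R}\|h(0)-h_c(\cdot-x_1)\|_{L^2}>0,\qquad \inf_{x_1\in\R}\|h(0)-h_c(\cdot-x_1)\|_{L^\infty}>0.
\]
In particular, the wave is orbitally unstable. Perturbations that are arbitrarily small in $H^N\times H^{N+1}$ drive the surface out of a fixed $L^2$ (and $L^\infty$) neighborhood of the translates of $h_c$.
\end{theorem}

\begin{remark}
Numerical quadrature gives $\theta_1\approx4.058$ and $c_1\approx9\cdot10^2$. These values are not used in the proofs. They suggest that the first of our eigenvalues becomes unstable at an amplitude of order $10^6$, far beyond the physical range of the model. Together with the small growth rate, this is consistent with the simulations mentioned above. We do not determine the smallest unstable speed, and we make no claim about moderate $c$.
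\end{remark}

The following heuristic picture guided the proof. A fast wave is an almost rigid slab of height $c^2$ sliding over a thin layer. Fluid columns are thrown up at its front, fall freely, and push the slab when they land at its rear. This delayed feedback has the characteristic equation $(2+s)\E^s=2-s$, whose roots $0$ and $\pm\I\theta_k$ all lie on the imaginary axis. Stability is thus decided by a correction of relative order $c^{-2}$. A conservation law reduces this correction to a single real function, and the Taylor coefficient of that function which carries the term $\log c$ can be computed exactly.

The paper is arranged as follows. In Section \ref{sec:II} we pass to mass coordinates, express the Evans function through data at the crest, and prove two exact identities. Section \ref{sec:III} contains the asymptotic analysis and the proof of Theorem \ref{th:main}. Theorem \ref{th:nonlin} is proved in Section \ref{sec:IV}. Two standard tools are recalled in Appendix \ref{app}. An asterisk denotes complex conjugation.

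\section{The auxiliary spectral problem}\label{sec:II}

\subsection{Mass coordinates}
Let $\chi(t,m)$ be the position of the particle with mass label $m$, so that $\chi_m=1/h$ and $\chi_t=u$. Rename $\sqrt3ct$, $\sqrt3m$, $\sqrt3\chi$, $u/c$, $p/c^2$ as $t$, $m$, $\chi$, $u$, $p$, and put $\eps:=c^{-2}$. Then \eqref{eq:sgn} takes the well-known form
\begin{equation}\label{eq:lag}
(1/h)_t=u_m,\qquad u_t+p_m=0,\qquad p=h^2(h_{tt}+\eps/2).
\end{equation}
The solitary wave is a function of $z=t-m$:
\[
h=Q(z),\quad u=\rho(z),\quad p=\rho(z)+\eps/2,\qquad \tau:=1/Q,\quad\rho:=1-\tau.
\]
The front of the wave corresponds to $z\to-\infty$. The profile satisfies
\begin{equation}\label{eq:Q}
Q''=\rho\tau^2-\tfrac\eps2(1-\tau^2),\qquad Q'=\rho\sigma,\qquad\sigma^2=1-\eps Q,\qquad\sigma'=-\tfrac\eps2\rho,
\end{equation}
where $\sigma$ decreases from $\beta:=\sqrt{1-\eps}$ to $-\beta$. We assume $\eps\le1/4$ and place the origin so that $Q(0)=2$ and $Q'(0)>0$. The crest is then at a point $z=\ell>0$. The function $Q$ is even about $\ell$, and $Q(\ell)=1/\eps$. Set
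\[
\cL:=\partial_z^2+q,\qquad q:=(2+\eps)\tau^3-3\tau^4.
\]
Differentiating the first equation in \eqref{eq:Q} gives $\cL Q'=0$.

Perturbations $\E^{\lambda t}(\eta,v,P)(z)$ of $(h,u,p)$ obey, with $D:=\partial_z+\lambda$,
\begin{equation}\label{eq:lin}
D(\tau^2\eta)=v',\qquad Dv=P',\qquad P=Q^2D^2\eta+(2\rho+\eps)\tau\eta.
\end{equation}
The first two equations hold if $\tau^2\eta=y''$, $v=Dy'$ and $P=D^2y$. The third one then leads to the system
\begin{equation}\label{eq:sys}
D^2\eta+q\eta=\tau^2(2\lambda y'+\lambda^2y),\qquad y''=\tau^2\eta.
\end{equation}
For $\lambda=0$ it has the solution
\[
\eta_0:=Q',\qquad y_0:=\int_{-\infty}^z\rho=\frac2\eps(\beta-\sigma).
\]

\begin{lemma}\label{lem:euler}
If $\re\lambda>0$ and \eqref{eq:sys} has a nontrivial solution decaying exponentially at both ends, then $\Lambda=\sqrt3c\lambda$ is an unstable eigenvalue.
\end{lemma}

\begin{proof}
The corresponding perturbation of $\chi$ is $\E^{\lambda t}y'$, because $\partial_my'=-\tau^2\eta$ and $Dy'=v$. On the wave, differentiation with respect to the position is $-Q\partial_z$. The perturbations of $h$ and $u$ at a fixed position are therefore $\E^{\lambda t}$ times
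\[
\eta+QQ'y'=Q(Qy')'\qquad\text{and}\qquad v+Q\rho'y'.
\]
They decay exponentially with all derivatives, and the first one does not vanish identically. Finally, $z$ is a function of $x-ct$ with derivative $-\sqrt3h_c$.
\end{proof}

\subsection{The Evans function}
We write \eqref{eq:sys} as a first order system for $Y=(\eta,\eta',y,y')$. Its coefficient matrix converges exponentially, as $z\to\pm\infty$, to a matrix $\mathbf A$ with characteristic polynomial
\begin{equation}\label{eq:char}
(\mu+\lambda)^2(\mu^2-1)+\eps\mu^2.
\end{equation}

\begin{lemma}\label{lem:jost}
There are $\lambda_0,\eps_0,C>0$ such that for $|\lambda|\le\lambda_0$ and $0<\eps\le\eps_0$ the system \eqref{eq:sys} has a solution with
\[
\eta(0)=Q'(0),\qquad |Y(z)|\le C\E^{z/2}\quad(z\le0).
\]
It is analytic in $\lambda$, real for real $\lambda$, and equal to $(\eta_0,y_0)$ for $\lambda=0$.
\end{lemma}

\begin{proof}
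For $z\le0$ we have $(Q-1)'=(Q-1)\sigma/Q\ge(Q-1)/3$. Hence the coefficient matrix is $\mathbf A+\mathbf R(z)$ with $|\mathbf R(z)|\le C\E^{z/3}$, uniformly in the parameters. On this half-line \eqref{eq:Q} also defines $Q$ for $\eps=0$, continuously in $\eps$.

For $\lambda=\eps=0$ the roots of \eqref{eq:char} are $1,0,0,-1$. So for small parameters there is a simple root $\mu$ near $1$, analytic in $\lambda$, and $\E^{(\mathbf A-\mu)z}$ is uniformly bounded for $z\ge0$. The Volterra equation
\[
Z(z)=(\mu^2,\mu^3,1,\mu)^\top+\int_{-\infty}^z\E^{(\mathbf A-\mu)(z-z')}\mathbf R(z')Z(z')\,dz'
\]
is solved by iteration and gives a solution $Y=\E^{\mu z}Z$. For $\lambda=0$, decay at $-\infty$ forces it to be a nonzero multiple of $(\eta_0,y_0)$. By continuity, $\eta(0)$ stays away from zero for small $\lambda$ and $\eps$, and we normalize.
\end{proof}

From now on $(\eta,y)$ denotes this solution. We introduce the crest values
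\begin{equation}\label{eq:ab}
a(\lambda):=\lambda\,(y'\,Dy)(\ell),\qquad b(\lambda):=(\eta\,D\eta)(\ell).
\end{equation}
Their sum is an Evans function in the sense of \cite{pw}, as the next lemma shows.

Let $(\hat\eta,\hat y)$ solve \eqref{eq:sys} with $-\lambda$ in place of $\lambda$, and put $\hat D:=\partial_z-\lambda$. Then
\[
(\hat\eta D\eta-\eta\hat D\hat\eta)'=\hat y''(2\lambda y'+\lambda^2y)-y''(-2\lambda\hat y'+\lambda^2\hat y).
\]
Consequently, for any solution $Y$ of \eqref{eq:sys}, the expression
\begin{equation}\label{eq:B}
B(Y,\hat Y):=\hat\eta D\eta-\eta\hat D\hat\eta-2\lambda y'\hat y'-\lambda^2(y\hat y'-y'\hat y)
\end{equation}
does not depend on $z$. This pairing is nondegenerate if $\lambda\ne0$.

\begin{lemma}\label{lem:evans}
If $\re\lambda>0$ and $a(\lambda)+b(\lambda)=0$, then $\sqrt3c\lambda$ is an unstable eigenvalue.
\end{lemma}

\begin{proof}
A root $\mu=\I\xi$, $\xi\in\R$, of \eqref{eq:char} gives $(\lambda+\I\xi)^2=-\eps\xi^2/(1+\xi^2)$, which is impossible for $\re\lambda>0$. Deforming $\eps$ to $0$, we see that exactly three roots have negative real part. Thus the solutions decaying exponentially at $+\infty$ form a three-dimensional space.

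The functions $(\hat\eta,\hat y)(z):=(\eta,y)(2\ell-z)$ solve the system for $-\lambda$ and decay at $+\infty$. The nonzero functional $B(\cdot,\hat Y)$ vanishes on the above space, so its kernel is that space. Evaluation at $z=\ell$ gives $B(Y,\hat Y)=2(a+b)=0$. Hence $Y$ decays at both ends, and Lemma \ref{lem:euler} applies.
\end{proof}

\subsection{Two identities on the imaginary axis}
For $\lambda=\I\omega$, $\omega\in\R$, define
\begin{equation}\label{eq:Delta}
\Delta(\omega):=\re(\eta^*D\eta)(\ell)-\omega^2\re(y^*y')(\ell).
\end{equation}
This function is real analytic and even.

\begin{lemma}\label{lem:flux}
For $\lambda=\I\omega$ we have
\[
|b|^2-|a|^2=\Delta\cdot\big(\Delta+2\omega^2\re(y^*y')(\ell)\big).
\]
\end{lemma}

\begin{proof}
The function $Y^*$ solves the system for $-\lambda$, and $B(Y,Y^*)=0$ because $Y$ decays at $-\infty$. This says that $\eta^*D\eta$ and $\lambda(y')^*Dy$ have the same imaginary part. At $z=\ell$ their moduli are $|b|$ and $|a|$, and the real part of the second one is $-\omega^2\re(y^*y')$.
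\end{proof}

The next formula is the source of the instability.

\begin{lemma}\label{lem:D2}
As $\omega\to0$ with $\eps$ fixed,
\[
\Delta(\omega)=\Delta_2\,\omega^2+O(\omega^4),\qquad\Delta_2=4(\artanh\beta-\beta).
\]
\end{lemma}

\begin{proof}
Expand $\eta=\sum\lambda^j\eta_j$ and $y=\sum\lambda^jy_j$. All coefficients are real and decay exponentially at $-\infty$. By \eqref{eq:sys} and \eqref{eq:Q}, $y_j''=\tau^2\eta_j$ and
\begin{equation}\label{eq:eta12}
\cL\eta_1=2\tau^2\rho-2Q''=\eps(1-\tau^2),\qquad
\cL\eta_2=\tau^2(2y_1'+y_0)-2\eta_1'-Q'.
\end{equation}
Since $Q'(\ell)=0$, we have $\Delta(0)=0$ and
\[
\Delta_2=(\eta_1\eta_1'-Q''\eta_2-y_0\rho)(\ell).
\]

Let a dot denote $\eps\partial_\eps$ at fixed $z-\ell$. By \eqref{eq:Q}, $\cL\dot Q=-\frac\eps2(1-\tau^2)$, so $\eta_1+2\dot Q$ is a multiple of $Q'$. Multiplying $Y$ by $1+\gamma\lambda$ with real $\gamma$ does not change $\Delta_2$. In this proof we may therefore assume $\eta_1=-2\dot Q$. Then $\eta_1'(\ell)=0$ and $y_1''=-2\dot\rho$.

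Multiply the equation for $\eta_2$ by $Q'$ and integrate over $(-\infty,\ell)$. As $\tau^2Q'=\rho'$, we get
\[
-(Q''\eta_2)(\ell)=\int_{-\infty}^\ell\big(\rho'(2y_1'+y_0)+4Q'\dot Q'-(Q')^2\big)\,dz.
\]
Integrating the first term by parts yields
\begin{equation}\label{eq:D2}
\Delta_2=2(\rho y_1')(\ell)+2\dot\cI-\cI,\qquad\cI:=\int_{-\infty}^\ell\big(\rho^2+(Q')^2\big)\,dz.
\end{equation}
Now $\rho(\ell)=\beta^2$ and
\[
y_1'(\ell)=-2\eps\partial_\eps\int_{-\infty}^\ell\rho\,dz=-2\eps\partial_\eps\frac{2\beta}\eps=\frac{4\beta}\eps+\frac2\beta.
\]
Using $\rho\,dz=-\frac2\eps d\sigma$ and $\rho=1-\eps/(1-\sigma^2)$, we find
\begin{equation}\label{eq:I}
\cI=\frac2\eps\Big(\beta+\frac{\beta^3}3\Big)+2\beta-4\artanh\beta,\qquad
\dot\cI=-\frac2\eps\Big(\beta+\frac{\beta^3}3\Big).
\end{equation}
Thus \eqref{eq:D2} equals $6(\beta^3-\beta)/\eps+2\beta+4\artanh\beta$, and $\beta^3-\beta=-\eps\beta$.
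\end{proof}

\begin{remark}\label{rem:mom}
The momentum of the wave is $\cP=\frac{2c}{\sqrt3}\cI$, and \eqref{eq:I} holds for all $c>1$. Hence $d\cP/dc=\frac2{\sqrt3}(\cI-2\dot\cI)>0$ for all $c>1$.
\end{remark}

\section{The limit of large speeds}\label{sec:III}

Throughout this section $c$ is large and
\[
T:=4/\eps=4c^2,\qquad s:=\lambda T,\qquad r:=z/T,\qquad\jz:=1+z,
\]
where $z$ and $s$ range over
\begin{equation}\label{eq:window}
0\le z\le\ell,\qquad|\re s|\le1,\qquad|\im s|\le\log^2T.
\end{equation}
We write $\tO(X)$ for a quantity bounded by $C(\log T)^CX$ with an absolute constant $C$. For example, $\lambda=\tO(T^{-1})$. If $f$ is analytic in $\lambda$, then $f_j$ is its $j$-th Taylor coefficient at $\lambda=0$, and $f_{\ge j}:=f-\sum_{i<j}\lambda^if_i$.

\subsection{The profile}
On $[0,\ell]$ we have $\frac12\le\rho\le1$ and $\sigma'=-2\rho/T$, with $\sigma(0)=\sqrt{1-2\eps}$ and $\sigma(\ell)=0$. Hence $\ell\le T$, and $1-\sigma$ is comparable with $\jz/T$. Since $Q=\frac T4(1-\sigma^2)$, it follows that
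\begin{equation}\label{eq:decay}
\tau\le C\jz^{-1},\qquad|q|\le C\jz^{-3}.
\end{equation}
In particular, Lemma \ref{lem:volt} applies to $\cL$ on $[0,\ell]$ with an absolute constant. Moreover, $\int_0^\ell\tau\,dz=O(\log T)$, so $\sigma=1-2r+\tO(T^{-1})$. This gives $\ell=T/2+\tO(1)$ and $Q=z(1-r)+\tO(1)$, and therefore
\begin{equation}\label{eq:prof}
\begin{gathered}
Q'=1-2r+\tO(\jz^{-1}),\qquad\rho=1+O(\jz^{-1}),\qquad y_0=z+\tO(1),\\
z^2\tau^2=(1-r)^{-2}+\tO(\jz^{-1}),\qquad TQ''(\ell)=-2\beta^4=-2+O(T^{-1}).
\end{gathered}
\end{equation}

\subsection{The leading order}
Put $n:=\E^{\lambda z}\eta$. Then $n'=\E^{\lambda z}D\eta$, $n_0=Q'$, and \eqref{eq:sys} becomes
\begin{equation}\label{eq:ny}
\cL n=\tau^2\E^{\lambda z}(2\lambda y'+\lambda^2y),\qquad y''=\tau^2\E^{-\lambda z}n.
\end{equation}
By Lemma \ref{lem:jost} and Cauchy's estimates, the values at $z=0$ of $n_{\ge j}$, $y_{\ge j}$ and their first derivatives are $\tO(T^{-j})$ for $j=1,2,3$. With $R_j(\zeta):=\E^\zeta-\sum_{i<j}\zeta^i/i!$, we also have
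\[
|\E^{\pm\lambda z}|\le\E,\qquad R_j(\pm\lambda z)=\tO(r^j).
\]

\begin{lemma}\label{lem:lead}
In the range \eqref{eq:window},
\begin{equation}\label{eq:apriori}
\begin{gathered}
|y_{\ge1}'|+\jz^{-1}|y_{\ge1}|=\tO(T^{-1}),\qquad|n_{\ge2}'|+\jz^{-1}|n_{\ge2}|=\tO(T^{-2}),\\
n_1=z+\tO(1).
\end{gathered}
\end{equation}
At the crest, up to errors $\tO(T^{-1})$,
\begin{equation}\label{eq:crest}
n(\ell)=\frac s2,\qquad Tn'(\ell)=s-2,\qquad\frac{y(\ell)}T=\frac12,\qquad y'(\ell)=1.
\end{equation}
\end{lemma}

\begin{proof}
Let $M_1:=\sup\jz^{-1}|n_{\ge1}|$ and $M_2:=\sup(|y_{\ge1}'|+\jz^{-1}|y_{\ge1}|)$, the suprema being over $[0,\ell]$. Since $\cL n_{\ge1}=\cL n$, Lemma \ref{lem:volt} and \eqref{eq:decay} give $M_1=\tO(T^{-1})(1+M_2)$. Integrating
\[
y_{\ge1}''=\tau^2\big(\E^{-\lambda z}n_{\ge1}+R_1(-\lambda z)Q'\big)
\]
gives $M_2=\tO(M_1+T^{-1})$. Hence both numbers are $\tO(T^{-1})$. Next,
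\[
\cL n_{\ge2}=\tau^2\big(2\lambda\rho R_1(\lambda z)+\E^{\lambda z}(2\lambda y_{\ge1}'+\lambda^2y)\big)=\tO(T^{-2}\jz^{-1}),
\]
and Lemma \ref{lem:volt} yields the bound on $n_{\ge2}$.

It remains to describe $n_1=zQ'+\eta_1$. Our normalization gives $\eta_1(0)=0$. Integrating the first equation in \eqref{eq:eta12} against $Q'$ over $(-\infty,0)$, we obtain $Q'(0)\eta_1'(0)=\eps/2$. The function $f:=\eta_1-2z^2/T$ thus has initial data $O(T^{-1})$, and
\[
\cL f=-\eps\tau^2-2qz^2/T=O(T^{-1}\jz^{-1}).
\]
So $f'=\tO(T^{-1})$ and $f=\tO(1)$. By \eqref{eq:prof},
\begin{align*}
n_1&=z(1-2r)+2zr+\tO(1)=z+\tO(1),\\
n_1'(\ell)&=\ell Q''(\ell)+4\ell/T+\tO(T^{-1})=1+\tO(T^{-1}).
\end{align*}
Now \eqref{eq:crest} follows from $n=Q'+\lambda n_1+n_{\ge2}$ and $y=y_0+y_{\ge1}$.
\end{proof}

We have $b=\E^{-2\lambda\ell}(nn')(\ell)$ and $2\lambda\ell=s+\tO(T^{-1})$. So for $|s|\ge1$ in the range \eqref{eq:window},
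\begin{equation}\label{eq:ratio}
a=\frac\lambda2(2+s)\big(1+\tO(T^{-1})\big),\qquad-\frac ba=\E^{-s}\,\frac{2-s}{2+s}\,\big(1+\tO(T^{-1})\big).
\end{equation}
The main term of $-b/a$ equals $1$ at $s=\I\theta_k$. It has modulus $1$ on the whole imaginary axis, so the next order is needed.

\subsection{The first correction}

\begin{lemma}\label{lem:corr}
For real $\theta$ with $|\theta|\le\log^2T$ and $s=\I\theta$,
\[
T^2\Delta(\theta/T)=\theta^2\big(\Delta_2+8-3J(\theta)\big)+4\re\big(s(s+2)\E^{s/2}\big)+\tO(T^{-1}).
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:D2} for the low order Taylor terms and compute the tails directly. Put $g(r):=r(1-r)$ and
\begin{align*}
F(r)&:=(1-2r)R_2(-sr)+srR_1(-sr)=\big[\E^{-sr}(1+(s-2)r)\big]_{\ge2},\\
G(r)&:=2sR_2(sr)+s^2rR_1(sr)=\big[\E^{sr}(2s+s^2r)\big]_{\ge3}.
\end{align*}
Both functions are $\tO(r^2)$.

\emph{Step 1: the tails.} By \eqref{eq:ny}, \eqref{eq:prof} and \eqref{eq:apriori},
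\begin{align*}
y_{\ge2}''&=\tau^2\big(Q'R_2(-\lambda z)+\lambda n_1R_1(-\lambda z)+\E^{-\lambda z}n_{\ge2}\big)\\
&=\tau^2\big(F+\tO(T^{-2}\jz)\big)=T^{-2}\big(F/g^2+\tO(\jz^{-1})\big).
\end{align*}
In particular, $y_{\ge2}'=\tO(T^{-2}\jz)$. Similarly,
\begin{align*}
\cL n_{\ge3}&=\tau^2\Big(2\lambda\rho R_2(\lambda z)+\lambda^2y_0R_1(\lambda z)
+2\lambda\big(R_1(\lambda z)y_{\ge1}'+y_{\ge2}'\big)+\lambda^2\E^{\lambda z}y_{\ge1}\Big)\\
&=\tau^2\big(G/T+\tO(T^{-3}\jz)\big)=T^{-3}\big(G/g^2+\tO(\jz^{-1})\big).
\end{align*}
Lemma \ref{lem:volt} gives $n_{\ge3}=\tO(T^{-3}\jz^2)$. Thus $qn_{\ge3}=\tO(T^{-3}\jz^{-1})$, and the last formula also holds for $n_{\ge3}''$. We integrate over $[0,\ell]$ and obtain, up to errors $\tO(T^{-2})$,
\begin{equation}\label{eq:tails}
\begin{aligned}
Tn_{\ge3}'(\ell)&=\frac1T\int_0^{1/2}\frac G{g^2}\,dr,&n_{\ge3}(\ell)&=\frac1T\int_0^{1/2}\Big(\frac12-r\Big)\frac G{g^2}\,dr,\\
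y_{\ge2}'(\ell)&=\frac1T\int_0^{1/2}\frac F{g^2}\,dr,&\frac{y_{\ge2}(\ell)}T&=\frac1T\int_0^{1/2}\Big(\frac12-r\Big)\frac F{g^2}\,dr.
\end{aligned}
\end{equation}
All four quantities are $\tO(T^{-1})$.

\emph{Step 2: expansion of $\Delta$.} For $\omega=\theta/T$,
\[
T\Delta=\re\big(n^*\cdot Tn'\big)(\ell)-\theta^2\re\big(T^{-1}y^*\cdot y'\big)(\ell).
\]
Split $n=(n_0+\lambda n_1+\lambda^2n_2)+n_{\ge3}$ and $y=(y_0+\lambda y_1)+y_{\ge2}$. The two Taylor polynomials alone contribute to $\Delta$ an even polynomial in $\omega$ that agrees with $\Delta$ up to second order. This contribution is therefore
\[
\Delta_2\omega^2+\omega^4(n_2n_2'-y_1y_1')(\ell)=\Delta_2\omega^2+\tO(T^{-3}).
\]
Here we used \eqref{eq:apriori} and Step 1 to bound $\lambda^2n_2=n_{\ge2}-n_{\ge3}$ and $\lambda y_1=y_{\ge1}-y_{\ge2}$.

Products of two tails contribute $\tO(T^{-2})$ to $T\Delta$. In the mixed terms, the Taylor polynomials may be replaced by the values \eqref{eq:crest} with an error of the same size. Since $s^*=-s$, we get from \eqref{eq:tails} that
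\[
T^2\Delta=\Delta_2\theta^2+\cN+\tO(T^{-1}),
\]
where
\[
\cN:=\int_0^{1/2}\re\Big\{\big((s+2)r-1-s\big)G+s^2(1-r)F^*\Big\}\frac{dr}{g^2}.
\]

\emph{Step 3: the integral.} The expression in braces is a power series in $s$ with real coefficients, starting at order $3$. If we drop the truncations in $F$ and $G$, it changes by a polynomial of degree at most $3$ and becomes
\[
s\E^{sr}\Big((2+sr)\big((s+2)r-1-s\big)+s(1-r)\big(1-(s+2)r\big)\Big)=-s(s+2)\E^{sr}(g'+2sg).
\]
Odd powers of $s$ have zero real part. Hence the integrand of $\cN$ is
\[
\re\Big[-s(s+2)\E^{sr}\,\frac{g'+2sg}{g^2}\Big]_{\ge4}
=\re\Big[s(s+2)\Big(\partial_r\frac{\E^{sr}}g-\frac{3s\E^{sr}}g\Big)\Big]_{\ge4}.
\]
In the term with the derivative there is no contribution from $r=0$, because $[s(s+2)\E^{sr}]_{\ge4}=O(r^2)$. The endpoint $r=\frac12$ contributes
\[
4\re\big[s(s+2)\E^{s/2}\big]_{\ge4}=4\re\big(s(s+2)\E^{s/2}\big)+8\theta^2.
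\]
The remaining term is $3\theta^2g^{-1}\re\big((s+2)(\E^{sr}-1)\big)$, and its integral is $-3\theta^2J(\theta)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Writing $1/g=1/r+1/(1-r)$, we find $J(\theta)=\frac\pi2\theta+O(\log\theta)$ as $\theta\to\infty$. Since $\theta_k=2\pi k+O(1)$,
\begin{equation}\label{eq:ckas}
\log c_k=\frac{3\pi^2}4k+O(\log(k+1)).
\end{equation}
Let $2c_k\le c$. Then $\theta_k=O(\log c)$, so the disc $|s-\I\theta_k|\le\frac12$ lies in the range \eqref{eq:window}.

By \eqref{eq:theta}, the number $(2+s)\E^{s/2}$ is real at $s=\I\theta_k$. Also, $\Delta_2=4\log(2c)-4+O(T^{-1})$ by Lemma \ref{lem:D2}. Lemma \ref{lem:corr} and \eqref{eq:ck} now give
\[
T^2\Delta(\theta_k/T)=4\theta_k^2\log(c/c_k)+\tO(T^{-1}).
\]
By \eqref{eq:crest}, $2\re(y^*y')(\ell)=T(1+\tO(T^{-1}))$. So Lemma \ref{lem:flux} and the first formula in \eqref{eq:ratio} imply
\begin{equation}\label{eq:gain}
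\log\Big|\frac ba\Big|=\frac{8\theta_k^2}{\theta_k^2+4}\,\frac{\log(c/c_k)}T+\tO(T^{-2})\qquad\text{at }s=\I\theta_k.
\end{equation}

On the disc, let $\Gamma_0(s)$ be the branch of $-s+\log\frac{2-s}{2+s}$ that vanishes at $\I\theta_k$. By \eqref{eq:ratio}, there is an analytic branch $\Gamma$ of $\log(-b/a)$ with $\Gamma-\Gamma_0=\tO(T^{-1})$. On a smaller disc the same bound holds for the derivatives. We have
\[
\Gamma_0'(\I\theta_k)=-\frac{\theta_k^2+8}{\theta_k^2+4},
\]
and $\Gamma_0''$ is bounded uniformly in $k$. By Rouch\'e's theorem, $\Gamma$ has a zero $s_k=\I\theta_k+\tO(T^{-1})$. Taylor's formula then gives
\[
s_k=\I\theta_k+\frac{\theta_k^2+4}{\theta_k^2+8}\,\Gamma(\I\theta_k)+\tO(T^{-2}).
\]
Taking real parts and using \eqref{eq:gain}, we arrive at
\[
\re s_k=\frac{8\theta_k^2}{\theta_k^2+8}\,\frac{\log(c/c_k)}T+\tO(T^{-2}).
\]
This is positive for large $c$, uniformly in $k$, because $\log(c/c_k)\ge\log2$. Since $a+b=0$ at $\lambda=s_k/T$, Lemma \ref{lem:evans} shows that $\Lambda_k=\frac{\sqrt3}{4c}s_k$ is an unstable eigenvalue. This proves (i).

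The numbers $\Lambda_k$ and $\Lambda_k^*$ are distinct unstable eigenvalues. By \eqref{eq:ckas}, the number of $k$ with $2c_k\le c$ is $\frac4{3\pi^2}\log c+O(\log\log c)$, which proves (ii). We take $c_0\ge2c_1$, so that there is at least one such $k$.\qed

\section{The nonlinear problem}\label{sec:IV}

In this section $c\ge c_0$ is fixed, and constants may depend on it.

\subsection{The linearized group}
As for the Euler equations \cite{em}, there is no loss of derivatives in Lagrangian variables. Indeed, \eqref{eq:lag} is equivalent to
\begin{equation}\label{eq:ode}
\begin{gathered}
h_t=-h^2u_m,\qquad u_t=-p_m,\\
(-\partial_m^2+h^{-4})\big(p-\tfrac\eps2\big)=2hu_m^2+\tfrac\eps2(h^{-2}-h^{-4}).
\end{gathered}
\end{equation}
Put $X_j:=H^j(\R)\times H^{j+1}(\R)$. For $j\ge1$ and $\inf h>0$, the operator $-\partial_m^2+h^{-4}\colon H^{j+2}\to H^j$ is invertible and depends smoothly on $h-1\in H^j$. So \eqref{eq:ode} is an ordinary differential equation for $(h-1,u)\in X_j$ with a smooth right-hand side.

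In the variables $(t,z)$, the difference $U=(h-Q,u-\rho)$ satisfies
\begin{equation}\label{eq:U}
U_t=AU+\mathcal R(U).
\end{equation}
Here $\mathcal R$ is smooth near $0$ in $X_j$, with $\mathcal R(0)=0$ and $\mathcal R'(0)=0$, and
\[
A\begin{pmatrix}\eta\\v\end{pmatrix}=\begin{pmatrix}-\eta'+Q^2v'+2Q\rho'\eta\\-v'+P'\end{pmatrix},\qquad
(-\partial_z^2+\tau^4)P=4Q\rho'v'+V\eta,
\]
where $V=2(\rho')^2+(4\rho+2\eps)\tau^5-\eps\tau^3$. The function $V-\eps$ decays exponentially. The operator $A+\partial_z$ is bounded on every $X_j$, $j\ge0$. Hence $A$ generates a group on $X_0$, and the domain of $A^j$ is $X_j$. The eigenvalue equation for $A$ is \eqref{eq:lin}.

\begin{lemma}\label{lem:growth}
The operator $A$ has an eigenvalue $\lambda$ with $\nu:=\re\lambda>0$ such that $\|\E^{tA}\|_{X_j\to X_j}\le C_j\E^{3\nu t/2}$ for all $t\ge0$ and $j\ge0$.
\end{lemma}

\begin{proof}
Identify $X_0$ with $L^2(\R;\C^2)$ through the variables $\sqrt\eps\,\eta$ and $(1+\partial_z)v$. We have $(1-\partial_z^2)P=\eps\eta+S$, where
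\[
S=4Q\rho'v'+(V-\eps)\eta+(1-\tau^4)P.
\]
Hence $(1+\partial_z)P'=\big((1-\partial_z)^{-1}-1\big)(\eps\eta+S)$. Also $v'=(1+\partial_z)v-v$. The product of a decaying function with $(1\pm\partial_z)^{-1}$, in either order, is compact on $L^2$. Therefore
\[
A=-\partial_z+A_\infty+\mathbf M(z)+K_1,\qquad
A_\infty=\sqrt\eps\begin{pmatrix}0&\partial_z(1+\partial_z)^{-1}\\\partial_z(1-\partial_z)^{-1}&0\end{pmatrix}.
\]
Here $A_\infty$ is bounded and skew-adjoint, $\mathbf M$ is an exponentially decaying matrix function, and $K_1$ is compact.

Let $\phi$ be a bounded function with $\phi'=-|\mathbf M|$, where $|\cdot|$ is the operator norm. The commutators of $\E^\phi$ with $(1\pm\partial_z)^{-1}$ are compact, because $\phi'$ decays. Thus
\[
\E^\phi A\E^{-\phi}=\big(-\partial_z+A_\infty+\mathbf M-|\mathbf M|\big)+K_2
\]
with $K_2$ compact. The operator in parentheses generates a contraction semigroup.

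By Section \ref{sec:III}, $A$ has eigenvalues in the open right half-plane. Theorem \ref{th:semi} provides one with maximal real part $\nu$, together with the bound on $X_0$. The bound on $X_j$ follows because $\E^{tA}$ commutes with $A^j$.
\end{proof}

\subsection{Proof of Theorem \ref{th:nonlin}}
Let $W=(\eta,v)$ be an eigenfunction for the eigenvalue $\lambda$ of Lemma \ref{lem:growth}. It belongs to every $X_j$. We claim that $\eta\notin\C Q'$. If $\eta=\gamma Q'$, then \eqref{eq:lin} gives $v=\gamma D\rho$ and $P'=\gamma D^2\rho$. Integration over $\R$ yields $\gamma\lambda^2\int\rho=0$. So $\gamma=0$ and $W=0$, a contradiction. After multiplying $W$ by a constant, we may assume that $\re\eta\notin\R Q'$.

For small $\delta>0$ consider the Lyapunov--Perron equation
\[
U(t)=\delta\re(\E^{\lambda t}W)+\int_{-\infty}^t\E^{(t-t')A}\mathcal R(U(t'))\,dt',\qquad t\le0,
\]
in $X_{N+1}$. We have $\int_{-\infty}^t\E^{3\nu(t-t')/2}\E^{2\nu t'}dt'=\frac2\nu\E^{2\nu t}$. So the right-hand side is a contraction on the set of continuous functions with $\|U(t)\|\le2\delta\|W\|\E^{\nu t}$. The fixed point solves \eqref{eq:U} and satisfies $U(0)=\delta\re W+O(\delta^2)$.

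Suppose that the depth at time $0$, which is $Q+\delta\re\eta+O(\delta^2)$, is a translate $Q(\cdot+z_\delta)$ for a sequence $\delta\to0$. Then $z_\delta=O(\delta)$, and passing to the limit gives $\re\eta\in\R Q'$. This was excluded. We fix a small $\delta$ for which the depth at time $0$ is not a translate of $Q$.

Now define $\chi$ by $\chi_m=1/h$ and $\chi_t=u$, return to the position variable, and undo the scaling. This gives a classical solution of \eqref{eq:sgn}. The depth determines the mass coordinate up to a constant, so $h(0)$ is not a translate of $h_c$. Its distance from $h_c(\cdot-x_1)$, in $L^2$ or in $L^\infty$, is continuous in $x_1$ and has a positive limit as $|x_1|\to\infty$. Hence both infima are positive.

It remains to prove the estimate for $t\le0$. Up to a reflection, a translation and the scaling, the position variable is $\Xi(z):=\int_0^zh^{-1}dz'$ for our solution and $\Xi_0(z):=\int_0^z\tau\,dz'$ for the wave. These maps are bi-Lipschitz uniformly in $t$. By the Cauchy--Schwarz inequality, $|\Xi(z)-\Xi_0(z)|\le C\E^{\nu t}|z|^{1/2}$. Since $Q'$ decays exponentially,
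\[
|Q(\Xi^{-1}(x))-Q(\Xi_0^{-1}(x))|\le C\E^{\nu t}|x|^{1/2}\E^{-|x|/C},
\]
and likewise for $\rho$. So the $L^2$ distance of $(h,u)(t)$ from a suitable translate of $(h_c,u_c)$ decays exponentially as $t\to-\infty$. By the chain rule, $(h-1,u)(t)$ is bounded in $H^{N+1}\times H^{N+2}$ in the position variable as well. Interpolation completes the proof.\qed

\appendix
\section{Volterra equations and semigroups}\label{app}

\begin{lemma}\label{lem:volt}
Let $f''+qf=f_0$ on $[0,\ell]$, and let $M:=\int_0^\ell\jz|q|\,dz$. Then
\[
\max\big\{|f'(z)|,\jz^{-1}|f(z)|\big\}\le\E^M\Big(|f(0)|+|f'(0)|+\int_0^z|f_0|\,dz'\Big).
\]
\end{lemma}

\begin{proof}
Put $w(z):=|f(0)|+\max_{[0,z]}|f'|$. Then $|f|\le\jz w$, and hence
\[
w(z)\le|f(0)|+|f'(0)|+\int_0^z\big(|f_0|+\langle z'\rangle|q|w\big)\,dz'.
\]
Apply Gronwall's inequality.
\end{proof}

The following statement is contained in \cite[Corollary IV.2.11 and Proposition IV.2.12]{en}.

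\begin{theorem}\label{th:semi}
Let $A_0$ generate a bounded $C_0$-semigroup on a Banach space, let $K$ be compact, and let $A=A_0+K$. For every $\gamma>0$, the spectrum of $A$ in $\{\re\lambda\ge\gamma\}$ consists of finitely many eigenvalues. If there are none, then $\|\E^{tA}\|\le C\E^{\gamma t}$ for $t\ge0$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{cc} J.~D.~Carter and R.~Cienfuegos, \emph{The kinematics and stability of solitary and cnoidal wave solutions of the Serre equations}, Eur. J. Mech. B Fluids \textbf{30} (2011), 259--268.

\bibitem{dk} V.~Duch\^ene and C.~Klein, \emph{Numerical study of the Serre--Green--Naghdi equations and a fully dispersive counterpart}, Discrete Contin. Dyn. Syst. Ser. B \textbf{27} (2022), 5905--5933.

\bibitem{em} D.~G.~Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

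\bibitem{en} K.-J.~Engel and R.~Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, New York, 2000.

\bibitem{gn} A.~E.~Green and P.~M.~Naghdi, \emph{A derivation of equations for wave propagation in water of variable depth}, J. Fluid Mech. \textbf{78} (1976), 237--246.

\bibitem{kp} T.~Kapitula and K.~Promislow, \emph{Spectral and Dynamical Stability of Nonlinear Waves}, Springer, New York, 2013.

\bibitem{ks} T.~Kapitula and A.~Stefanov, \emph{A Hamiltonian--Krein (instability) index theory for solitary waves to KdV-like eigenvalue problems}, Stud. Appl. Math. \textbf{132} (2014), 183--211.

\bibitem{kn} A.~Kostenko and N.~Nicolussi, \emph{On the Hamiltonian--Krein index for a non-self-adjoint spectral problem}, Proc. Amer. Math. Soc. \textbf{146} (2018); arXiv:1712.01702.

\bibitem{li1} Y.~A.~Li, \emph{Linear stability of solitary waves of the Green--Naghdi equations}, Comm. Pure Appl. Math. \textbf{54} (2001), 501--536.

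\bibitem{li2} Y.~A.~Li, \emph{Hamiltonian structure and linear stability of solitary waves of the Green--Naghdi equations}, J. Nonlinear Math. Phys. \textbf{9} (2002), suppl.~1, 99--105.

\bibitem{lz} Z.~Lin and C.~Zeng, \emph{Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. \textbf{275} (2022), no.~1347.

\bibitem{mid} D.~Mitsotakis, B.~Ilan and D.~Dutykh, \emph{On the Galerkin/finite-element method for the Serre equations}, J. Sci. Comput. \textbf{61} (2014), 166--195.

\bibitem{psw} R.~L.~Pego, P.~Smereka and M.~I.~Weinstein, \emph{Oscillatory instability of solitary waves in a continuum model of lattice vibrations}, Nonlinearity \textbf{8} (1995), 921--941.

\bibitem{pw} R.~L.~Pego and M.~I.~Weinstein, \emph{Eigenvalues, and instabilities of solitary waves}, Philos. Trans. Roy. Soc. London Ser. A \textbf{340} (1992), 47--94.

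\bibitem{serre} F.~Serre, \emph{Contribution \`a l'\'etude des \'ecoulements permanents et variables dans les canaux}, La Houille Blanche \textbf{8} (1953), 374--388 and 830--872.

\bibitem{ss} M.~Stanislavova and A.~Stefanov, \emph{On the spectral problem $\mathcal Lu=\lambda u'$ and applications}, Comm. Math. Phys. \textbf{343} (2016), 361--391.

\end{thebibliography}

\end{document}
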